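\documentclass[12pt]{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{main}{Main Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathcal C}
\newcommand{\K}{\mathcal K}
\newcommand{\U}{\mathcal U}
\newcommand{\inte}{\operatorname{int}}
\newcommand{\sgn}{\operatorname{sgn}}

\title[Integrable geodesic flows with positive metric entropy]{Completely integrable Finsler geodesic flows with positive metric entropy on every surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct on every closed surface a smooth reversible Finsler metric whose geodesic flow is completely integrable and has positive metric entropy. Integrability has its usual smooth meaning: there is a $C^\infty$ first integral independent of the Hamiltonian on an open dense set. In particular, Kozlov's obstruction to integrability in genus at least two does not hold for smooth Finsler metrics. We start from a surface with Donnay--Burns--Gerber caps and perturb lens maps infinitely many times. Each perturbation opens an integrable island through a prescribed open set and keeps an invariant cone field outside the islands.
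\end{abstract}

\section{Introduction}

Complete integrability is usually regarded as the opposite of chaos, and in the analytic category this is justified. Kozlov \cite{Ko} proved that an analytic Riemannian metric on a surface of genus at least two has no additional analytic first integral. Paternain \cite{Pa} showed that integrable systems with two degrees of freedom and a tame singular set have zero topological entropy. Very recently Liu, Liu and Zhang \cite{LLZ} proved that analytically integrable geodesic flows have zero entropy.

Smooth integrals are less restrictive. Using flat functions, as Butler \cite{Bu} had done, Bolsinov and Taimanov \cite{BT} found an integrable geodesic flow with positive topological entropy on a $3$-manifold. Its chaotic set has measure zero, so its metric entropy vanishes. Two questions arise. Can a smooth integrable geodesic flow have positive \emph{metric} entropy? Can the geodesic flow on a surface of genus at least two be smoothly integrable? The second is a question of Bangert, see \cite{BM}. To our knowledge both have remained open, for Finsler metrics as well as for Riemannian ones.

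Much more is known about \emph{nearly} integrable systems. Burago and Ivanov \cite{BI} realized perturbations of dual lens maps by Finsler metrics and obtained positive metric entropy near round spheres. Chen \cite{Ch} combined their method with Donnay--Burns--Gerber (DBG) caps \cite{D,BG} to treat the flat $3$-torus. After the work of Berger and Turaev \cite{BeT}, this was extended to all integrable Hamiltonians \cite{BCI} and to Riemannian metrics near the round $2$-sphere \cite{S}. None of these results gives a perturbed flow which is itself integrable.

In this paper we answer both questions for Finsler metrics.

\begin{main}
Every closed connected surface carries a $C^\infty$ reversible Finsler metric whose geodesic flow is completely integrable and has positive metric entropy with respect to the Liouville measure.
\end{main}

The Riemannian case is not settled here, see Remark \ref{rem2}.

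We follow the scheme of \cite{Ch}: the entropy comes from caps that preserve a cone field, and all changes are made on return maps and then realized by Finsler metrics. Such a cap also contains an island on which the flow is integrable. Our task is to make islands dense. Simply creating elliptic orbits is not enough, since this leaves regions of unknown dynamics around them. We therefore keep an invariant cone field outside the islands at every stage.

To make this possible we first slow the flow down along a separatrix, in the spirit of Katok \cite{Ka}. Near this separatrix a $C^\infty$-small perturbation can cancel the hyperbolicity gained along one chosen excursion, while all other orbits still satisfy the cone condition. The result is a degenerate closed geodesic through a prescribed open set. We open it into an island bounded by separatrices, as in Przytycki's example \cite{Pr}. The use of slow regions and commutators to amplify small perturbations was suggested by \cite{BGH}.

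\section{Preliminaries}

Let $\varphi$ be a smooth reversible Finsler metric on a closed surface $M$. Its geodesic flow $\Phi^t$ on the unit cotangent bundle $U^*M$ is the Reeb flow of $\alpha=p\,dq$, and the Liouville measure is $\alpha\wedge d\alpha$. We identify the unit cotangent bundles of different metrics by radial projection. The involution $\iota(q,p)=(q,-p)$ reverses the flow. Images under $\iota$ are called \emph{mirror images}.

The flow is \emph{completely integrable} if there is an invariant function $f\in C^\infty(U^*M)$ with $df\ne0$ on an open dense set. The homogeneous extension of $f$ then Poisson commutes with the Hamiltonian and is independent of it on an open dense set.

Let $\chi^+$ be the upper Lyapunov exponent, and put
\[
\bar\chi(\varphi):=\int\chi^+\,\alpha\wedge d\alpha=\inf_{t>0}\frac1t\int\log\|D\Phi^t\|\,\alpha\wedge d\alpha .
\]
The second expression shows that $\bar\chi$ is upper semicontinuous in the $C^\infty$ topology. By Pesin's formula \cite{P}, the metric entropy is positive if and only if $\bar\chi>0$.

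An orbit segment joining two transversals defines a \emph{holonomy} map between them, which preserves the area form $d\alpha$. A \emph{cone} in a plane is a set of lines forming a closed proper arc with nonempty interior. Choose vectors $e_1,e_2$ on its edges, spanning the cone and a parallelogram of unit area, and put $Q(v_1e_1+v_2e_2)=v_1v_2$. An area-preserving linear map $A$ taking one cone into another has, up to sign, a matrix with entries $a,b,c,d\ge0$. Hence
\begin{equation}\label{Q}
Q(Av)\ge(1+2bc)\,Q(v)\qquad\text{for $v$ in the cone.}
\end{equation}
The same holds for $A^{-1}$, $|Q|$ and the complementary cones, cf. \cite{W}.

We need a local version of the dual lens map theorem of \cite{BI} for surfaces, see also \cite{Ch2}. We prove it because we also need the $C^2$ threshold.

\begin{lemma}\label{insert}
Let $\Delta$ be a small transversal disc, and let $g$ be the time-one map of a Hamiltonian $G_s$ compactly supported in $\inte\Delta$. Suppose that $\sup_s\|G_s\|_{C^2}$ is less than a certain constant, which depends only on $\varphi$ near $\Delta$. Then we can change $\varphi$ in a short flow box starting at $\Delta$, and in its mirror image, so that the holonomy across the box is precomposed with $g$. The new metric is reversible, and it tends to $\varphi$ in $C^\infty$ as $G\to0$ in $C^\infty$.
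\end{lemma}

\begin{proof}
In suitable coordinates $U^*M$ is locally a graph $p_1=-\mathcal H(q_1,z)$, where $z=(q_2,p_2)$ and $\partial_{p_2}^2\mathcal H>0$. The geodesics are the orbits of the Hamiltonian flow $\psi_{q_1}$ of $\mathcal H$, with time $q_1$. After a holonomy we may assume $\Delta\subset\{q_1=0\}$. Let $\beta(q_1)$ increase from $0$ to $1$ inside the box, and add $\beta'(q_1)\,G_{\beta(q_1)}(\psi_{q_1}^{-1}z)$ to $\mathcal H$. The new flow is $\psi_{q_1}\circ g_{\beta(q_1)}$, where $g_s$ is the flow of $G_s$. Strict convexity in $p_2$ persists if $G$ is $C^2$-small. Finally make the symmetric change at the opposite covectors.
\end{proof}

We say that $g$ is \emph{inserted} at $\Delta$. By generating functions, any area-preserving map which is compactly supported in $\inte\Delta$ and sufficiently close to the identity can be inserted, at the cost of a small change of the metric.

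\section{Surfaces with Donnay--Burns--Gerber caps}

Fix $\kappa,R,d>0$. A \emph{cap} is a disc with a smooth metric $dl^2+\rho(l)^2d\theta^2$, $0\le l\le l_1=\pi R+d$, such that:

(a) $\rho=2R\sin(l/2R)$ for $l\le\pi R$, so this part is a round hemisphere;

(b) $\rho'<0$ on $(\pi R,l_1)$, and $\rho=R\cosh\kappa(l-l_1)$ near $l_1$.

\noindent This is a variant of the non-ergodic DBG cap of \cite{Ch}. Its boundary is a geodesic of length $2\pi R$, and it can be glued smoothly to a surface of curvature $-\kappa^2$. Let $c$ be the Clairaut integral. The sets $\{c\ge R\}$ and $\{c\le-R\}$ over the cap are invariant solid tori. A geodesic with $|c|<R$ crosses the cap in finite time.

\begin{lemma}\label{cap}
A crossing of the cap acts on the Jacobi data $(J,J')$ by $-\left(\begin{smallmatrix}1&s\\0&1\end{smallmatrix}\right)$ with $s>0$. Along a meridian $s\le2d$.
\end{lemma}

\begin{proof}
The hemisphere contributes $-\mathrm{Id}$. On each of the two crossings of the band $\pi R\le l\le l_1$, the rotational Killing field gives the positive Jacobi field $y=\sqrt{\rho^2-c^2}$, and $y'=0$ at both ends. Concatenate the two crossings. A second solution is $y\int y^{-2}dt$, so $s=y(0)^2\int y^{-2}dt$.
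\end{proof}

\begin{lemma}\label{surface}
Every closed connected surface has a Riemannian metric made of caps and a part $M_0$ of curvature $-\kappa^2$, with the following property. There is a hyperbolic closed geodesic $\Gamma$ through the pole of a cap with $R=1$, whose linearized return map $P_0$ at the pole is as close to the identity as we wish.
\end{lemma}

\begin{proof}
Take the pair of pants of curvature $-\kappa^2$ with three boundary geodesics of length $\pi$. The common perpendicular of two of them has length $d$, where
\[
\cosh\kappa d=\frac{\cosh(\kappa\pi/2)}{\cosh(\kappa\pi/2)-1}.
\]
Thus $d\to0$ and $\kappa^2d\to0$ as $\kappa\to\infty$. Pass to the double cover which unwraps these two boundary circles. It is a sphere with two holes of length $2\pi$ and two of length $\pi$. The perpendicular lifts to two arcs, whose feet are antipodal on both long circles.

Close the long holes by caps with $R=1$ and band width $d$, and one short hole by a cap with $R=1/2$. Close the last hole by a cap, by identifying antipodal points, or by a surface of curvature $-\kappa^2$ with one geodesic boundary component. This gives every topological type.

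The two arcs and two meridians form a closed geodesic $\Gamma$. At the boundary of a long cap its linearized return map is conjugate to
\[
\left[\begin{pmatrix}1&s\\0&1\end{pmatrix}\begin{pmatrix}\cosh\kappa d&\kappa^{-1}\sinh\kappa d\\ \kappa\sinh\kappa d&\cosh\kappa d\end{pmatrix}\right]^2
\]
by a bounded matrix. This has positive entries and tends to the identity. The transport from the boundary to the pole is also bounded, by the formulas in the preceding proof.
\end{proof}

Over $M_0$ we have $(JJ')'=J'^2+\kappa^2J^2$. By Lemma \ref{cap}, the cone $\{JJ'\ge0\}$ is therefore strictly invariant along every segment that starts and ends over the interior of $M_0$.

\section{Admissible metrics}

We first describe the slow region. Fix a smooth odd function $B$ with $B'>0$ off $0$, such that $B(Y)\le Y$ for $Y>0$, $B(Y)=e^{-1/Y}$ for $0<Y\le1/4$, and $B(Y)=Y$ for $Y\ge1$. Take intervals $I_1<J_1<I_2<J_2<\cdots$ inside an interval of length $\ell$. Let $b:\R\to[0,1]$ be a smooth function equal to $1$ outside that interval, such that:
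\begin{itemize}
\item $b=0$ on each $J_n$;
\item $b>0$ to the left of $J_1$ and between consecutive $J_n$;
\item $b$ is a constant smaller than $|I_n|/100$ on $I_n$.
\end{itemize}
On the half-plane $\{y>0\}$ use the symplectic coordinates $X=-\log y$, $Y=xy$, and put
\[
H=b(X)\,Y+(1-b(X))\,B(Y).
\]
This function equals $xy$ off a compact set, and we extend it by $xy$ to the plane.

A level $H=h\ne0$ is a graph $Y=Y(X,h)$, and the time needed to traverse it is $\int\partial_hY\,dX$. We have $\partial_h^2Y=-H_{YY}/H_Y^3$, and $H$ is convex in $Y$ on $(0,1/4]$. Hence $\partial_h^2Y\cdot\sgn h\le C$, with $C$ independent of $b$. Let $\tau(h)$ be the time of passage from a line $X=\mathrm{const}$ to a line $x=\pm\mathrm{const}$. For the Hamiltonian $xy$ one has $\tau'=-1/h$. We fix $\ell$ so small that, when the first line precedes the support of $1-b$ and the second follows it,
\begin{equation}\label{twist}
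-\tau'(h)\sgn h\ge\frac1{2|h|}.
\end{equation}

Let $X_n$ be the midpoint of $I_n$. A \emph{gate of order $n$} is a closed geodesic together with a transversal disc and coordinates $(x,y)$ on it, with the following property. The area form is a constant multiple of $dx\wedge dy$, and for some $\lambda\in(0,1]$ the return map $F$ is the time-$\lambda$ map of $H$ near the segment $\{Y=0,\ X\ge X_n\}\cup\{0\}$. Let $Z$ be the invariant annulus swept out by the smaller segment $\{Y=0,\ X\ge\min J_n\}\cup\{0\}$.

The line $X=X_n$ is the \emph{entrance}. Two lines $x=\pm x_0$, with $x_0$ small, are the \emph{exits}. At each of them we describe an orbit by $(t,h)\in\R/\lambda\mathbb Z\times\R$, where $h=H$ and $t$ is the $H$-time elapsed since that line. We describe directions by their slopes $\zeta=\delta t/\delta h$. Write
\[
T_\psi(t,h)=(t+\psi(h),h).
\]
Passage through the gate is the map $T_{-\tau}$, which adds $-\tau'(h)$ to all slopes. Note that $-\tau'(h)\sgn h\to+\infty$ as $h\to0$. The orbits with $h=0$ at the entrance form a surface $W^s$. Those with $h=0$ at the exits form surfaces $W^u_\pm$.

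\begin{definition}
A reversible metric is \emph{admissible of order $n$} if it comes with the following data.

(A1) Finitely many disjoint closed invariant solid tori, called \emph{islands}, which are permuted by $\iota$. For each island there is a smooth first integral supported in it, whose differential is nonzero on an open dense subset of it.

(A2) A gate of order $n$, disjoint from its mirror image and from the islands. Let $\U$ be the complement of the islands, $Z$ and $\iota Z$. This set is open and connected.

(A3) A compact subset $N=\iota N\subset\U$ of a transversal surface, whose interior meets every orbit in $\U$. It avoids the set swept out in one lap by a neighborhood of the segment defining the gate.

(A4) A continuous cone field $\C$ on $N$, which $\iota$ takes to the complementary cone field, and continuous cone fields with $\C^-\subset\inte\C$ and $\C\subset\inte\C^+$. The holonomy along every segment from $N$ to $N$ takes $\C^+$ into $\C^-$. On $N$, the tangent lines of $W^u_\pm$ lie in $\C^-$, and those of $W^s$ lie outside $\C^+$.
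\end{definition}

\begin{lemma}\label{exponent}
For an admissible metric, at almost every point of $N$ the vectors in $\C$ have positive forward exponent, and the vectors outside $\C$ have positive backward exponent. If the first return from $G\subset N$ multiplies $Q$ on $\C$ by at least $\vartheta^2>1$, then $\bar\chi\ge\operatorname{area}(G)\log\vartheta$.
\end{lemma}

\begin{proof}
By (A4) the factor in \eqref{Q} is uniformly greater than $1$, and $|Q(v)|\le C|v|^2$ on $N$. Almost every point of $N$ returns with positive frequency, and the exponents exist as limits by Oseledets' theorem. This gives the first claim. In the same way, $\chi^+$ is at least $\log\vartheta$ times the frequency of visits to $G$. The integral of this frequency is $\operatorname{area}(G)$.
\end{proof}

\begin{lemma}\label{dense}
For an admissible metric, every nonempty open subset of $\U$ meets an orbit along which $W^u_+$ and $W^s$ intersect transversally.
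\end{lemma}

\begin{proof}
Around any point of $\inte N$ there are a small coordinate square $R\subset N$ and $\theta<1$ with the following property. Directions in $\C^-$ have slope at most $\theta$ over the first axis, and directions outside $\C$ have slope at most $\theta$ over the second. Let $R'$ be a much smaller concentric square. A curve of the first kind and a curve of the second kind which pass through $R'$ and cross $R$ must intersect.

Consider a Legendrian curve through a point of $R'$, and suppose that its projection to $R$ along the flow is of one of these kinds. If $R$ is small, the curve has bounded length in a flow box over $R$, and it cannot leave the box in the flow direction. So if it is long enough on both sides, its projection crosses $R$.

\emph{Every arc of $W^s$ through $R'$ extends across $R$.} The surface $W^s$ is foliated by Legendrian lines $c$ with $c(s+1)=\Phi^T(c(s))$. Here $T>0$ is the period of the closed orbit to which $W^s$ is asymptotic. One end of $c$ tends to $Z$, so it leaves the box. Suppose that the other end stayed in the box. Since $|Q|$ does not decrease backward in time, the lengths of the arcs $c([s-1,s])$ would be bounded below, which is impossible. The same argument applies to $W^u_+$.

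\emph{The closure of $W^s$ in $\U$ is open.} This closure is invariant, so by (A3) it suffices to consider a point of it in $\inte N$. Take $R$ and $R'$ centered there, so that an arc of $W^s$ passes through $R'$ and crosses $R$. Let $V'\subset R'$ be open. By Lemma \ref{exponent}, Fubini's theorem and recurrence, there is a segment in $V'$ tangent to $\C$ such that:
\begin{itemize}
\item almost all of its tangent vectors have positive exponent;
\item some interior point $z$ of it returns to $V'$ at arbitrarily late times.
\end{itemize}
Lift the segment to a Legendrian curve through $z$. By Fatou's lemma, the lengths of the images of both of its halves tend to infinity. At a late return of $z$ the image therefore projects to a curve which is tangent to $\C^-$ and crosses $R$. This curve meets $W^s$. Hence $V'$ meets $W^s$, and $R'$ lies in the closure of $W^s$.

Since $\U$ is connected, $W^s$ is dense in $\U$. Reversing time, so is $W^u_+$. Now take $R$ so that all its orbits meet the given open set. Both surfaces contain arcs which pass through $R'$ and cross $R$, and these arcs intersect transversally.
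\end{proof}

\begin{lemma}\label{passage}
For an admissible metric there are $w_0,C_0>0$ with the following properties for orbits with $|h|\le w_0$ at the entrance or at an exit.

(a) The holonomy from $N$ to the entrance takes $\C^+$ into $\{|\zeta|\le C_0\}$.

(b) The holonomy from an exit to $N$ takes $\{|\zeta|\ge C_0\}$ into $\C^-$.

(c) Such an orbit meets $\inte N$ before the entrance and after the exit, with no other passage at such a level through the gate or its mirror image in between.
\end{lemma}

\begin{proof}
By (A3), each orbit through the circle $h=0$ at the entrance has met $\inte N$ earlier. By compactness, all nearby orbits have done so within a bounded time. A segment of bounded length cannot contain a whole passage at a very small level, and this gives (c).

The segments of bounded length from $N$ to the circle form a compact family. Along each of them the image of $\C^+$ omits the direction $\delta h=0$, by (A4). So (a) holds for the last visit to $N$, and then for earlier visits by (A4). The exits are treated in the same way.
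\end{proof}

In particular, a passage which changes slopes by at least $3C_0$ in absolute value satisfies the cone condition of (A4). The proof applies equally to any saddle whose stable directions lie outside the cones and whose unstable directions lie inside them.

\section{Construction of an admissible metric}

\begin{lemma}\label{base}
Every closed connected surface carries an admissible metric of order $1$.
\end{lemma}

\begin{proof}
Start with the metric of Lemma \ref{surface}. The islands are the sets $\{\pm c\ge R\}$ in the caps, with the integrals $\exp(-1/(c^2-R^2))$.

Take a transversal to $\Gamma$ at the pole. Choose linear symplectic coordinates $(x,y)$ on it, along eigenvectors of $P_0$ of equal length, so that $P_0$ is the time-$\lambda$ map of $xy$. Cutting off a generating function at a small scale, we insert a map which makes the return map linear near the origin. Its Hamiltonian is as small as we wish in $C^2$. Each passage of the flow box is preceded and followed by a segment of fixed length over $M_0$, so the cone $\{JJ'\ge0\}$ remains strictly invariant.

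Every orbit outside the islands, other than $\Gamma$ and $\iota\Gamma$, meets a fixed compact set which lies over $\inte M_0$ and avoids these two orbits. We can therefore choose as $N$ a symmetric finite union of disjoint small transversal discs over $\inte M_0$, which avoids a neighborhood of $\Gamma$ and $\iota\Gamma$ and whose interior meets all those orbits. Put $\C=\{JJ'\ge0\}$. A segment from $N$ to $N$ begins and ends with a definite time over $M_0$, and this gives $\C^\pm$. Along $\Gamma$'s stable and unstable manifolds, $JJ'$ increases from visit to visit of $M_0$ and tends to zero at one end. This gives the conditions on tangent lines.

Now replace $xy$ by $r_0^2H(z/r_0)$, where $z=(x,y)$ and $r_0$ is small. The map to be inserted is generated by $\lambda r_0^2(H-xy)(\cdot/r_0)$ composed with the linear flow. In the coordinates $(x,y)$ this has $C^2$-norm $O(\lambda)$, uniformly in $r_0$. Let $\omega$ be the angle between the eigenvectors. In the coordinates $(J,J')$ the norm is then $O(\lambda/\sin\omega)=O(\|P_0-\mathrm{Id}\|)$. The flow box lies in a round hemisphere of fixed radius, so Lemma \ref{insert} applies once $P_0$ is close enough to the identity.

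Only passages with $|h|\le r_0^2$ have changed, and \eqref{twist} is invariant under the rescaling. Apply Lemma \ref{passage} to the linear saddle, with entrance and exits independent of $r_0$. For small $r_0$ it shows that (A3) and (A4) still hold. In the coordinates $z/r_0$ we have a gate of order $1$.
\end{proof}

\section{Perturbation of the gate}

\begin{lemma}\label{A}
Let $\varphi$ be admissible of order $n$, let $V\subset\U$ be open and nonempty, and let $r\in\mathbb N$. There are reversible metrics arbitrarily $C^r$-close to $\varphi$, equal to $\varphi$ near the islands, with a gate of order $n+1$ and new data $N,\C$ having the following properties.

(i) Some closed geodesic through $V$ meets $N$ in a single point $z_*\in\inte N$. In symplectic coordinates $(x,p)$ centered at $z_*$, its return map $P$ is given by $p=-\partial_x\tilde L$, $p'=\partial_{x'}\tilde L$, where
\begin{equation}\label{gen}
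\tilde L(x,x')=\tfrac12m(x,x')(x'-x)^2+\tfrac\gamma2(x^4+x'^4),\qquad m,\gamma>0,
\end{equation}
and
\begin{equation}\label{hess}
\delta x'\,\delta p'-\delta x\,\delta p\ge c\,(x^2+x'^2)(\delta x^2+\delta x'^2),\qquad c>0 .
\end{equation}
Near $z_*$, the cone $\C$ contains $\{\delta x\,\delta p\ge0\}$ and has $\{\delta p=0\}$ as an edge. The map $DP$ takes $\C$ into $\{\delta x\,\delta p\ge0\}$ and away from the direction $\delta x=0$.

(ii) Conditions (A1)--(A4) hold with one exception: the inclusion of $\C^+$ in $\C^-$ is asserted only for first returns starting outside a given neighborhood of $\{z_*,\iota z_*\}$, and $\C^\pm$ may depend on that neighborhood.

(iii) The first returns affected by the changes of $\varphi$, $N$ and $\C$ start in a set of arbitrarily small area.
\end{lemma}

\begin{proof}
Every change below is accompanied by its mirror image. The two take place in disjoint regions. By Lemma \ref{passage}(c) and symmetry, it is enough to check one of them.

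\medskip\noindent\textbf{Step 1. The excursion.}
By Lemma \ref{dense} there is an orbit $O\subset W^u_+\cap W^s$ through $V$. Let $S(t,h)=(t',h')$ be the holonomy along $O$ from the exit to the entrance, with $S(t_{\rm out},0)=(t_{\rm in},0)$. By transversality $\partial h'/\partial t\ne0$.

We may assume that $\partial h'/\partial t>0$. Indeed, suppose it is negative. The gate maps the half of the curve $S(\{h=0\})$ with $h'>0$ to a spiral which accumulates on $\{h=0\}$ in $C^1$, with $\delta t<0$. This spiral crosses $S^{-1}(\{h'=0\})$ near $(t_{\rm out},0)$. We get a homoclinic orbit which follows $O$ twice and has the positive sign.

Write $t=-\partial_1L(h,h')$ and $t'=\partial_2L(h,h')$. Then $L_{12}<0$, and $S$ acts on slopes by
\begin{equation}\label{mob}
\zeta\mapsto L_{22}-\frac{L_{12}^2}{\zeta+L_{11}}.
\end{equation}
For a small parameter $\eta>0$, to be chosen last, put $x=h-\eta$ and
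\[
\Psi(h)=-L(h,h)+\gamma x^4,\qquad E(h)=-\int_0^h\partial_1L(s,s)\,ds+\tfrac\gamma2x^4,\qquad p=t-E'(h).
\]
In the coordinates $(x,p)$, the map $T_{\Psi'}\circ S$ has generating function
\[
\tilde L=L(h,h')+\Psi(h')+E(h)-E(h').
\]
Apart from the quartic terms, $\tilde L$ vanishes to second order on the diagonal. So it has the form \eqref{gen}, with $m$ close to $-L_{12}(0,0)$.

The left side of \eqref{hess} is the Hessian of $\tilde L$ evaluated on $(\delta x,\delta x')$. It is at least
\[
\tfrac m2(\delta x'-\delta x)^2-C(x^2+x'^2)(\delta x^2+\delta x'^2)+6\gamma(x^2\delta x^2+x'^2\delta x'^2),
\]
with $C$ independent of $\gamma$ and $\eta$. Use $x^2\delta x'^2\le2x^2\delta x^2+2x^2(\delta x'-\delta x)^2$ and the symmetric inequality. We can then fix $\gamma$ so large that \eqref{hess} holds for $h,h'$ in a neighborhood of $0$ independent of $\eta$.

\medskip\noindent\textbf{Step 2. The new cones.}
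Take $z_0\in O\cap\inte N$, and transport the exit coordinates along $O$ to a neighborhood of $z_0$ in $N$. By (A4), the cone there is the complement of a bounded interval of slopes $(\beta_1,\beta_2)$ containing $-L_{11}$. Note that $E''$ is close to $-L_{11}-L_{12}>-L_{11}$.

Take small discs $T\subset\inte T^+$ around $z_0$. Change $\beta_2$ continuously inside $T^+$, keeping it between its old value and $E''(h)$, so that $\beta_2=E''(h)$ on $T$. Remove from $N$ all other points which lie on the excursions through $\inte T^+$, from exit to entrance.

We can choose $w_0$ and $C_0$ before $T^+$, so that Lemma \ref{passage} also holds for these cones and $|\tau'|\ge5C_0$ for $0<|h|\le w_0$. We take $w_0$ so small that the passages at these levels avoid the islands and the excursion $O$. We then take $T^+$ so small that its excursions meet $V$, and start and end at levels $|h|<w_0$.

Choose closed intervals $\omega_1\subset\inte\omega_2$ centered at $t_{\rm in}$, such that $S^{-1}(\omega_2\times\{0\})$ and $(\omega_2+t_{\rm out}-t_{\rm in})\times\{0\}$ lie in $\inte T$. Let $k_0\ge0$ be a smooth function on $\R/\lambda\mathbb Z$ which vanishes near $\omega_1$ and exceeds $5C_0+\sup|\Psi''|$ outside $\omega_2$.

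\medskip\noindent\textbf{Step 3. The perturbation.}
Fix a small $\nu>0$ depending only on $r$. Put $\Lambda=\log(1/\eta)$, $\varepsilon=\eta^{1+\nu}$ and $u=(h-\eta)/\varepsilon$. From now on constants do not depend on $\eta$.

Let $\beta(X)$ be a cutoff which equals $1$ on a neighborhood of the gap between $I_n$ and $I_{n+1}$, and is supported in $(X_n+|I_n|/4,\ X_{n+1}-|I_{n+1}|/4)$. Let $D=\{X_n\le X\le X_{n+1},\ |H|\le w_0\}$. Fix a reference Hamiltonian
\[
H_{\rm ref}=H+\sigma_0\,\beta(X)\,Y\xi_0(Y).
\]
Here $\xi_0$ is a cutoff near $0$ with support so small that the change lies inside $D$, and $\sigma_0>0$ is so small that $\partial_YH_{\rm ref}>0$ on $D$. We make three changes.

\emph{(a) Unblocking $J_n$.} Let $\phi$ be convex and nondecreasing, with $\phi(s)=1$ for $s\le1/2$ and $\phi(s)=s$ for $s\ge2$. For $\sigma\in[\eta^{1-\nu},2\eta^{1-\nu}]$ put
\[
\tilde B(Y)=\sigma Y\,\phi\big(B(Y)/\sigma Y\big).
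\]
This function is convex on $(0,1/4]$, equals $\sigma Y$ for $|Y|\le c/\Lambda$, and differs from $B$ by at most $\sigma\Lambda^C$ in $C^r$. Replace $B$ by $\beta\tilde B+(1-\beta)B$ in the formula for $H$, and call the result $\tilde H$.

Let $\theta_0(h)$ be the time to cross $D$ for $H_{\rm ref}$, minus the time for $\tilde H$. The function $\tilde H$ is convex in $Y>0$, and $\tilde H_Y\ge c\sigma$, $|\tilde H_{YY}|\le\Lambda^C\tilde H_Y$. Hence
\begin{equation}\label{theta}
\theta_0'\sgn h\ge-C,\qquad|\theta_0'|\le\Lambda^C\sigma^{-2}.
\end{equation}
On the levels $|h|\le4\eta$ both Hamiltonians are linear in $Y$ up to $O(\eta^\infty)$. There $\theta_0$ is constant up to $O(\eta^\infty)$, with all derivatives. As $\sigma$ varies, $\theta_0(\eta)$ varies by much more than $\lambda$. We choose $\sigma$ so that $\theta_0(\eta)\in\lambda\mathbb Z$.

Let $-\psi_0(h)$ be the time from the entrance to the exit, computed with $H_{\rm ref}$ in $D$ and with $H$ elsewhere. This function does not depend on $\eta$, and $\psi_0'\sgn h\to+\infty$ as $h\to0$. On $[\eta/2,4\eta]$ we have
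\begin{equation}\label{psi}
\psi_0'\ge c\,\eta^{-2}\Lambda^{-2},\qquad|\psi_0^{(j)}|\le\Lambda^{C_j}\eta^{-1-j}.
\end{equation}
The first bound comes from $J_{n+1}$, where $Y=1/\log(1/h)$; the other contributions are positive or bounded. For the second bound, observe that $YH_Y\ge H$ by convexity, and that $|(Y\partial_Y)^jH|\le C\Lambda^jH$ on these levels. The latter is clear for $Y\ge1/(2\Lambda)$, while for smaller $Y$ we have $Y^{-j}B\le C\eta^{3/2}$. Inverting the function $\log Y\mapsto\log H$ gives $|(h\partial_h)^jY|\le\Lambda^{C_j}$, which is what we need.

\emph{(b) Two twists.} Let $G$ be a smooth function supported in $[-2,2]$, with $\int G=0$ and $G(u)=u^2/2$ on $[-1,1]$. Put $g(h)=\eta^\nu G(u)$. Let $\xi(u)$ be a cutoff supported in $(-1,1)$, equal to $1$ on $[-1/2,1/2]$ and monotone on each side of $0$. Put $\Sigma_0=\theta_0+\psi_0$, choose $j\in\mathbb Z$ with $|\Psi'(\eta)+j\lambda-\Sigma_0(\eta)|\le\lambda$, and let
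\[
d=\xi(u)\,(\Psi'+j\lambda-\Sigma_0)+d_1 .
\]
Here $d_1$ is a multiple of a fixed bump function of $h/\eta$, supported in $[2\eta,3\eta]$ and chosen so that $\int d\,dh=0$. By \eqref{psi}, $|d^{(i)}|\le\Lambda^{C_i}\eta^{-1+\nu}\varepsilon^{-i}$ and $|d_1'|\le\Lambda^C\eta^{-2+2\nu}=o(\psi_0')$. Our aim is to replace $\theta_0$ and $\psi_0$ by
\[
\theta=\theta_0+g,\qquad\psi=\psi_0+d-g .
\]

Over $J_n$ and $J_{n+1}$ the level curves are horizontal lines $Y=Y(h)$. Replace them by $Y=Y(h)+\beta_*(X)A(h)$, where $\beta_*$ is a bump of integral $1$ in the interval concerned. This increases the passage time by $A'(h)$. We take $A'=-g$ over $J_n$ and $A'=g-d$ over $J_{n+1}$, with $A$ supported in $[\eta/2,4\eta]$.

To estimate this change, put $v=h/\eta$. Before the change, $\partial_vY$ is comparable to $\eta^\nu$ over $J_n$ and to $\Lambda^{-2}$ over $J_{n+1}$. In both cases $\partial_vA=o(\partial_vY)$, so the new curves are the levels of a smooth function. The derivatives of $Y(X,v)$ of order $i$ are $O(\eta^{-C_i\nu})$. Inverting, the old and the new Hamiltonian $\eta\,v(X,Y)$ both have $C^{r'}$-norm $O(\eta^{1-C_{r'}\nu})$ in the region of the change. For any prescribed $r'$ this tends to zero if $\nu$ is small. Let $\tilde F$ be the time-$\lambda$ map of the resulting Hamiltonian.

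\emph{(c) A conjugation.} Use the time $t$ and the energy $h$ of $H_{\rm ref}$ as coordinates near $D$, and put
\[
\K(t,h)=(t,h+k(t)),\qquad k=\eta^{2+\nu}k_0 .
\]
This map preserves area, commutes with the time-$\lambda$ map of $H_{\rm ref}$, and tends to the identity in $C^\infty$. Replace $\tilde F$ by $\K^{-1}\tilde F\K$ on $D$. Near $\partial D$ nothing changes, because there $\tilde F$ is the time-$\lambda$ map of $H_{\rm ref}$.

As $\eta\to0$, the new return map tends to $F$ in $C^{r'}$. The difference is supported in a fixed disc which avoids the islands. Taking $r'$ sufficiently larger than $r$, we realize it by Lemma \ref{insert}. Nothing has changed near $\{Y=0,\ X\ge X_{n+1}\}$, so we have a gate of order $n+1$. The passage from the old entrance to the exits is now
\[
\Theta=T_\psi\circ\K^{-1}\circ T_\theta\circ\K .
\]

\medskip\noindent\textbf{Step 4. The cone condition.}
A first return which does not pass the gate or its mirror image at a level $|h|\le w_0$ is an old segment with old cones. It remains to study $\Theta$. Put
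\[
h_1=h+k(t),\quad t_1=t+\theta(h_1),\quad h_2=h_1-k(t_1),\quad t_2=t_1+\psi(h_2).
\]
By \eqref{theta}, $\eta^{2+\nu}\theta'\to0$ uniformly. Differentiating, we find that a slope with $|\zeta|\le C_0$ goes to
\begin{equation}\label{slope}
\zeta_2=\zeta+\theta'(h_1)+\psi'(h_2)+O\big(\eta^{2+\nu}(1+\theta'(h_1)^2)\big).
\end{equation}
Fix $w>0$, independent of $\eta$, such that $|\psi_0'|$ is much larger than $C_0$ and the constant in \eqref{theta} when $|h|\le2w$. There are three cases.

\emph{Case 1: $w\le|h|\le w_0$.} Here $\Theta$ tends to the old passage map in $C^1$, so $|\zeta_2|\ge3C_0$.

\emph{Case 2: $|h|\le w$ and $|h-\eta|>3\varepsilon$.} The error in \eqref{slope} is $o(1+|\theta'|)$, and $\psi'(h_2)\sgn h_2\ge\frac12|\psi_0'(h_2)|$. The term $\theta'(h_1)$ has the sign of $h_2$ or is bounded. Indeed, this follows from \eqref{theta} unless $h_1$ and $h_2$ have different signs, and in that event $\theta'(h_1)=O(\eta^\infty)$. Again $|\zeta_2|\ge3C_0$.

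\emph{Case 3: $|h-\eta|\le3\varepsilon$.} Here $\theta'=O(\eta^{-1})$, so the error in \eqref{slope} is $o(1)$. Also $t_1=t+o(1)$ modulo $\lambda$. Put $\Sigma=\theta+\psi=\Sigma_0+d$, and evaluate $u$ at $h_2$. Since $h_1-h_2=k(t_1)$ and $\eta^{2+\nu}g''=G''(u)$, we get
\begin{equation}\label{slope2}
\zeta_2=\zeta+\Sigma'(h_2)+G''(u)\,k_0(t)+o(1).
\end{equation}
If $|u|\ge1$, then $\Sigma'=\Sigma_0'$ is very large by \eqref{psi}, and we are done. Let $|u|\le1$, so that $G''=1$. We have
\[
\Sigma'-\Psi''=(1-\xi)(\Sigma_0'-\Psi'')+\varepsilon^{-1}\xi'(u)\,(\Psi'+j\lambda-\Sigma_0).
\]
By \eqref{psi} both terms are nonnegative. If $t\notin\omega_2$ or $\Sigma'\ge5C_0$, it follows that $\zeta_2\ge3C_0$.

Suppose finally that $t\in\omega_2$ and $\Sigma'\le5C_0$. Then $1-\xi=O(\eta^2\Lambda^2)$, and \eqref{psi} gives $\Sigma=\Psi'+j\lambda+o(1)$. Since $\Psi'(\eta)\to t_{\rm out}-t_{\rm in}$, we get $t_2=t+t_{\rm out}-t_{\rm in}+o(1)$. So the segment starts in $T$ and ends in $T$. By \eqref{mob}, the smallest slope in the image of the cone under $S$ is the image of the edge $\delta p=0$. By \eqref{hess}, after adding $\Psi''$ this slope exceeds $E''$ by at least $c(x^2+x'^2)$.
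\begin{itemize}
\item If $t\notin\omega_1$, then $|x|$ is bounded below at the starting point, because $L_{12}\ne0$. This margin absorbs the term $o(1)$ in \eqref{slope2}.
\item If $t\in\omega_1$, then $k$ vanishes near $t$ and near $t_1$, so $\Theta=T_\Sigma$ exactly. We have $\Sigma'\ge\Psi''$, and there is no error term.
\end{itemize}
In both situations $\zeta_2$ is finite and $\zeta_2>E''$, unless $x=x'=0$.

The exceptional point $z_*$, given by $x=p=0$, is fixed. Near it the return map is exactly $T_{\Psi'}\circ S$. This proves (i). The segments considered last form a compact family, so the inclusion of cones is uniform outside any neighborhood of $z_*$.

The new surface $W^s$ is $\{h_2=0\}$. At the old entrance it is $C^1$-close to $\{h=0\}$, so by Lemma \ref{passage}(a) its tangent lines lie outside $\C^+$. For $W^u_\pm$ we use Lemma \ref{passage}(b). An orbit which has lost a visit to $\inte N$ meets $T^+$ or $\iota T^+$, which lie in $\inte N$. An orbit which meets the perturbation has met $\inte N$ by Lemma \ref{passage}(c). This proves (ii). Since $w_0$ and $T^+$ are arbitrarily small, (iii) follows.
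\end{proof}

\section{Perturbation of the degenerate geodesic}

\begin{lemma}\label{B}
Let a metric be as in Lemma \ref{A}. By an arbitrarily $C^r$-small perturbation, supported arbitrarily near $z_*$ and $\iota z_*$, we can make it admissible of order $n+1$, with the old islands and a new pair of islands containing $z_*$ and $\iota z_*$ in their interiors. The affected first returns start in a set of arbitrarily small area.
\end{lemma}

\begin{proof}
\emph{Normal form.} Give $x$ weight $1$ and $p$ weight $2$, and put $m_0=m(0,0)$. By \eqref{gen},
\[
x'=x+p/m_0+\cdots,\qquad p'=p+4\gamma x^3+\cdots,
\]
where the dots have higher weight. Thus $P^*-\mathrm{Id}$ raises weights, and its formal logarithm exists. Consequently $P$ is formally the time-one map of a Hamiltonian $p^2/2m_0-\gamma x^4+\cdots$.

For $a\ge1$, the bracket of the leading part with $p^{a-1}x^{b+1}$ is a nonzero multiple of $p^ax^b$ plus a multiple of $p^{a-2}x^{b+4}$; the second term is absent if $a=1$. So formal symplectic changes of coordinates remove, weight by weight, all higher terms containing $p$. By Borel's lemma, there are smooth symplectic coordinates, again called $(x,p)$, in which $P$ agrees to infinite order at $0$ with the time-one map of
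\[
\mathcal H=p^2/2m_0-s(x)^4,\qquad s(0)=0,\quad s'(0)>0 .
\]

Cut off a generating function of the flat difference at a small scale. This $C^r$-small perturbation makes $P$ equal to the time-one map of $\mathcal H$ near $0$. It changes $DP$ at $z$ by $O(|z|^3)$, whereas the margin in \eqref{hess} has order $|z|^2$. So \eqref{hess} persists in the old coordinates, and $\C$ remains strictly invariant except at $0$.

Along a stable separatrix, the Hamiltonian vector field is invariant and tends to $0$. If it belonged to $\C$, then \eqref{hess} would keep $\delta x\,\delta p$ above a positive constant on its later iterates. Hence it lies outside $\C$. In the same way the unstable separatrices are tangent to $\inte\C$.

Remove from $N$ a small open box $W=\{|x|<x_1,\ |p|<p_1\}$, which the separatrices leave through its vertical sides. Place entrances and exits on the lines $|x|=x_1/2$. As in Lemma \ref{passage}, there are $e_0$ and $C_0$ with the following property. A passage with $|\mathcal H|\le e_0$ satisfies the cone condition if its time $\tau$, as a function of the energy, has $|\tau'|\ge3C_0$.

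\emph{The island.} Let $\xi(x)$ be a cutoff equal to $1$ near $0$ and supported in $|x|<x_1/4$. Replace the potential $s^4$ by
\[
V_\delta=(s^2-\delta^2\xi)^2 ,
\]
and cut this change off for $p_1/2\le|p|\le 3p_1/4$. The new Hamiltonian $\mathcal H_\delta$ tends to $\mathcal H$ in $C^\infty$ as $\delta\to0$. It has two saddles at $s=\pm\delta$, $p=0$, both on the zero level. The disc $\{|s|\le\delta,\ \mathcal H_\delta\le0\}$ is invariant. It sweeps out the new island, with the first integral $\exp(1/\mathcal H_\delta)$ extended by zero.

We claim that $|\tau'|\to\infty$ as the energy and $\delta$ tend to $0$. Orbits of small energy do not meet the cutoff in $p$. An orbit of energy $e>0$ passes by the island, and
\[
|\tau'(e)|=c\int(e+V_\delta)^{-3/2}dx\ge c\int(e+\delta^4+s^4)^{-3/2}dx\to\infty .
\]
An orbit of energy $-e<0$ outside the island turns back, say in the region $s>\delta$. There $V_\delta$ is increasing and convex, provided $x_1$ and then $\delta$ are small. Let $a$ be its concave inverse, and let $v_1=V_\delta(x_1/2)$. Then
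\[
\tau=c\int_0^{v_1-e}a'(e+v)\,v^{-1/2}dv .
\]
Since $a'>0$ and $a''\le0$, for a fixed $v_0<v_1/2$ we obtain
\[
|\tau'|\ge c\,v_0^{-1/2}\big(a'(e)-a'(e+v_0)\big).
\]
Here $a'(e)\to\infty$, while $a'(e+v_0)$ stays bounded. This proves the claim.

Decrease $e_0$ so that $|\tau'|\ge3C_0$ for all nonzero energies of absolute value at most $e_0$ and all small $\delta$. The other orbits cross $W$ in a bounded number of steps. For $\delta=0$ they satisfy the cone condition uniformly, by compactness. They therefore satisfy it for small $\delta$.

An orbit which meets $\overline W$ and is not in the island leaves $\overline W$ in forward or backward time, and then it meets $\inte N$. This gives (A3). The segments from the exits of the gate to $N$, and from $N$ to its entrance, are unchanged. Hence the conditions on $W^s$ and $W^u_\pm$ persist. We realize both perturbations of $P$ by Lemma \ref{insert}, and remove $\iota W$ from $N$ as well.
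\end{proof}

\section{The limit metric}

\begin{proof}[Proof of Main Theorem]
Let $\varphi_1$ be the metric of Lemma \ref{base}. By (A4) and \eqref{Q}, there is $\vartheta>1$ such that every first return to its set $N$ multiplies $Q$ on $\C$ by at least $\vartheta^2$. Let $a_0>0$ be the area of this set.

Let $V_1,V_2,\dots$ be a base of nonempty open sets of $U^*M$. Suppose that the admissible metric $\varphi_i$ has been constructed. If $V_i$ meets the interior of an island, put $\varphi_{i+1}=\varphi_i$. Otherwise $V_i$ meets $\U$. Lemmas \ref{A} and \ref{B} then give an admissible metric $\varphi_{i+1}$, which equals $\varphi_i$ near the old islands and has an island whose interior meets $V_i$.

We make these perturbations so small that $\varphi_i$ converges in $C^\infty$ to a reversible Finsler metric $\varphi$. We also arrange that the original first returns affected at step $i$ start in a set of area less than $2^{-i-1}a_0$. At every stage, the unaffected ones then start in a set of area at least $a_0/2$. By Lemma \ref{exponent},
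\[
\bar\chi(\varphi_i)\ge\tfrac12a_0\log\vartheta\qquad\text{for all }i .
\]
Upper semicontinuity gives the same bound for $\varphi$. So $\varphi$ has positive metric entropy.

Once an island has been created, the metric on it never changes. Hence all the islands are invariant under the geodesic flow of $\varphi$, and their integrals $f_j$ are integrals of this flow. The islands are disjoint, and the union of their interiors meets every $V_i$. Choose $c_j>0$ so small that $f=\sum c_jf_j$ converges in $C^\infty$. On the interior of the $j$-th island we have $f=c_jf_j$. Therefore $df\ne0$ on an open dense subset of $U^*M$, and the flow is completely integrable.
\end{proof}

\begin{remark}
The Lyapunov exponents vanish almost everywhere in the islands. So the set where they are positive has positive measure, and up to a null set it is nowhere dense. This is a form of the essential coexistence discussed in \cite{CHP}, with the regular set, rather than the chaotic one, being open and dense.
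\end{remark}

\begin{remark}\label{rem2}
Our integral is independent of the Hamiltonian on an open dense set, but not on a set of full measure. This is unavoidable when the metric entropy is positive. We do not know whether a surface of genus at least two carries an integrable flow with independence almost everywhere. Nor does our method give Riemannian examples, since Lemma \ref{insert} changes the metric only near one pair of opposite directions.
\end{remark}

\end{document}
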